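\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\adj}{\operatorname{adj}}

\title[Finite generation and growth rate]{Finite generation and the growth rate of symplectic homology of affine varieties}
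\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We will show that the symplectic cohomology of every smooth complex affine variety is a finitely generated algebra over any Noetherian coefficient ring. Over a field, its growth rate is exactly its Krull dimension, so it is an integer unless the algebra vanishes. This refines McLean's upper bound. As an application we give a $2$-connected manifold whose loop spaces grow polynomially but whose cotangent bundle is not symplectomorphic to a smooth affine variety. The proof controls sphere bubbling using finite dimensional models for spaces of meromorphic discs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper gives an algebraic reason for the polynomial growth of the symplectic homology of an affine variety. The ring is finitely generated, and the growth rate is its dimension.

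Let $A$ be a connected smooth complex affine variety of dimension $n\geq 1$. It is the completion of a Liouville domain $\overline A$, so it has a symplectic cohomology $SH^*(A;\K)$. This is a unital, $\Z/2$-graded, graded commutative $\K$-algebra. Up to regrading it is the group called symplectic homology in \cite{McL12}. If $\K$ is a field, let $a(\lambda)$ be the rank of the map to $SH^*(A;\K)$ from its truncation at Reeb orbits of length $\leq\lambda$. The {\it growth rate}, introduced in \cite[Section 4]{Sei08}, is
\[\Gamma(A):=\limsup_{\lambda\to\infty}\frac{\log a(\lambda)}{\log\lambda}.\]

A {\it polarized compactification} of $A$ is a smooth projective variety $M\supset A$ whose boundary $D=M\setminus A$ is a simple normal crossing divisor $D_1\cup\dots\cup D_k$, together with integers $\kappa_i>0$ making $\sum_i\kappa_iD_i$ very ample. These exist by resolution of singularities. The {\it depth} of $D$ is the largest number of components through one point, and $m_A$ is the smallest depth of a polarized compactification.

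McLean proved that $\Gamma(A)\leq m_A$ \cite[Theorem 1.1]{McL12}. His proof counts periodic orbits. It does not say which real numbers occur as $\Gamma(A)$, whether the upper limit is a limit, or how $\Gamma(A)$ is related to the product. Our main results are the following.

\begin{theorem}\label{thm:fg}
Let $\K$ be a commutative Noetherian ring, and take a polarized compactification of $A$ with $k$ boundary components. There are classes $\vartheta_1,\dots,\vartheta_k\in SH^{\mathrm{ev}}(A;\K)$ such that $SH^*(A;\K)$ is a finitely generated module over the subalgebra that they generate. In particular $SH^*(A;\K)$ is a finitely generated $\K$-algebra.
\end{theorem}

\begin{theorem}\label{thm:growth}
Let $\K$ be a field with $SH^*(A;\K)\neq0$, and let $d$ be the Krull dimension of $SH^{\mathrm{ev}}(A;\K)$. Then $d\leq m_A$, and there is a $C>0$ such that
\[C^{-1}\lambda^d\leq a(\lambda)\leq C\lambda^d\]
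for all large $\lambda$. Hence $\Gamma(A)=d\in\{0,1,\dots,m_A\}$.
\end{theorem}

Both theorems will be proven in Section \ref{sec:affine}. Along the way we show that the spectral sequence of Ganatra and Pomerleano always degenerates at a finite page. Viterbo's theorem gives the following consequence for free loop spaces.

\begin{corollary}\label{cor:cotangent}
Let $Q$ be a closed oriented manifold with $T^*Q$ symplectomorphic to a smooth affine variety. Then the Chas--Sullivan ring of $Q$ with coefficients in $\Z/2$ is finitely generated. If $Q$ is spin, the same is true over any Noetherian ring, and the torsion of $H_*(\cL Q;\Z)$ is killed by a single positive integer.
\end{corollary}

The obstructions in \cite{McL12} and in its sequel \cite{McL18} apply when the homology of the free or based loop space of $Q$ grows faster than $\lambda^{\dim Q}$. Finite generation detects manifolds which pass both tests.

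\begin{corollary}\label{cor:example}
Let $Q^{11}$ be the unit sphere bundle of the pullback of $TS^6$ under a degree one map $S^3\times S^3\to S^6$. Over every field the free and based loop spaces of $Q$ have growth rate at most $3$. However $T^*Q$ is not symplectomorphic to a smooth affine variety.
\end{corollary}

Finite generation was known under extra hypotheses on the compactification. Ganatra and Pomerleano built a multiplicative spectral sequence converging to $SH^*(A)$. They deduced finite generation when the reduced divisor $D$ is ample and its strata are connected \cite[Theorem 1.3]{GP20}. Pomerleano \cite{Pom21} proved finite generation over a field when $D$ is anticanonical, using logarithmic stable maps and stabilizing divisors, and some of his results extend to log nef pairs. Related periodicity theorems for periodic Reeb flows, under index or monotonicity assumptions, are in \cite{Ueb19,GS26}. We take the spectral sequence from \cite{GP20}, and the algebra in Section \ref{sec:algebra} follows \cite{GP20,Pom21}. The new step is the construction of the classes $\vartheta_i$ with no assumption on the canonical class or on the rational curves in $M$.

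Budur \cite{Bud26} has recently defined an algebra from the formal loop space of $A$, and has conjectured that it is isomorphic to $SH^*(A;\Q)$. For log Calabi--Yau pairs he obtains classes in his algebra from closures of contact loci in Drinfeld's local models. Our classes are Floer theoretic counterparts of such cycles, and we use an analytic version of the same models. We neither use nor prove his conjecture.

Two aspects of \cite{McL12} are not improved here. We work with untwisted coefficients, so the background class $b$ of that paper is zero (in characteristic $2$ this is no restriction). Also our proof uses the complex structure in the interior of $A$, so it says nothing new about other fillings of $\partial\overline A$.

Here is an outline of the argument. The first page of the spectral sequence is a finite module over a ring generated by classes $t_1,\dots,t_k$, one for each $D_i$. So it is enough to lift each $t_i$ to a Floer cocycle. The natural candidate, often called a Borman--Sheridan class, counts Floer planes $u:\C\to M$ which meet $D$ once, at $u(0)\in D_i$ \cite{GP21}. The difficulty is that trees of spheres can bubble off at $0$. These can be multiply covered, lie inside $D$ and have negative Chern number.

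We never form a moduli space of these spheres. Instead we arrange for $u$ to be holomorphic near $0$ for the integrable complex structure, so that it is a meromorphic map to $A\subset\C^N$ there. The space of meromorphic discs with bounded pole order is locally the product of a finite dimensional complex analytic set and a Banach ball. Bubbling happens exactly when the pole order drops, and this is an analytic condition. So the discs which occur as limits form a set of real codimension at least two, whatever the bubbles are (Section \ref{sec:discs}). A generic perturbation supported away from the disc then ensures that moduli spaces of dimension $\leq1$ miss this set.

\section{Main definitions and properties}

\subsection{Regularizations}

Fix a polarized compactification. We embed $M$ in $\P^N$, with $N>n$, so that $A=M\cap\C^N$ and the hyperplane at infinity cuts out $\sum_i\kappa_iD_i$. Let $J_M$ be the complex structure of $M$. Let $\omega_0$ be the Fubini--Study form, scaled to be Poincar\'e dual to $\sum_i\kappa_iD_i$. For $I\subset\{1,\dots,k\}$ put $D_I:=\bigcap_{i\in I}D_i$.

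A {\it regularization} consists of a Hermitian metric and connection on each normal bundle $L_i$ of $D_i$, and of tubular neighbourhoods $\pi_i:U_i\to D_i$ identified with disc bundles in $L_i$. We write $r_i$ for the radius and $\alpha_i$ for the connection $1$-form. These are required to be compatible. Namely $U_I:=\bigcap_{i\in I}U_i$ is identified with a polydisc bundle $\pi_I:U_I\to D_I$ in $\bigoplus_{i\in I}L_i$, so that $\pi_i$ forgets the $i$th summand and $r_i,\alpha_i$ are pulled back from that summand. It is a regularization {\it for $\omega$} if
\begin{equation}\label{eq:reg}
\omega|_{U_I}=\pi_I^*(\omega|_{D_I})+\tfrac12\sum_{i\in I}d(r_i^2\alpha_i)\qquad\text{for all }I.
\end{equation}

We call $\omega$ {\it adapted} if it has a regularization and is joined to $\omega_0$ by a path of cohomologous symplectic forms for which every $D_I$ is symplectic. Adapted forms exist by \cite[Theorem 2.13]{FMZ18}, which builds on \cite[Section 5]{McL12}.

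\subsection{Symplectic cohomology}

Our conventions are $\omega(\cdot,X_H)=dH$ and
\[\cA(\gamma):=-\int\gamma^*\theta+\int_0^1H(t,\gamma(t))\,dt.\]
The Floer equation is $\partial_su+J_t(\partial_tu-X_H)=0$, with output at $s=-\infty$. For an adapted form $\omega$, the following model of $SH^*(A)$ is constructed in \cite[Section 2]{GP20}.

\begin{enumerate}
\item[(F1)] There is a primitive $\theta$ of $\omega|_A$ which makes $A$ a finite type convex symplectic manifold, deformation equivalent to the standard one. On the fibres of $\pi_I$ it equals $\sum_{i\in I}(\frac12r_i^2-\frac{\kappa_i}{2\pi})\alpha_i$. So for a disc $u:B\to M$ with boundary in $A$,
\begin{equation}\label{eq:stokes}
\int_Bu^*\omega=\int_{\partial B}u^*\theta+\sum_j\kappa_j\,(u\cdot D_j).
\end{equation}

\item[(F2)] There are Liouville domains $A_\ell$ exhausting $A$, whose radial coordinates $R_\ell$ extend over $D$. There are non-degenerate Hamiltonians $H_\ell:S^1\times M\to\R$ whose flows preserve each $D_j$. Each $H_\ell$ is a small perturbation of a non-negative convex function of $R_\ell$, which is zero on the inner side of a thin collar of $\partial A_\ell$ and is $\lambda_\ell(R_\ell-1)$ on the outer side. The slopes $\lambda_\ell$ tend to infinity.

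There is a shell $\{R_\ell^-\leq R_\ell\leq R_\ell^+\}\subset A$ on which $H_\ell=\lambda_\ell(R_\ell-1)$ exactly. Every $1$-periodic orbit lies either in $D$ or on the inner side of the shell. We use generic loops $J_\ell$ of $\omega$-tame almost complex structures which preserve each $TD_j$ and satisfy $\theta\circ J_\ell=dR_\ell$ on the shell.

The orbits in $A$ generate a complex $CF^*(H_\ell)$ whose differential counts Floer cylinders in $A$, and $SH^*(A)=\varinjlim_\ell HF^*(H_\ell)$.

\item[(F3)] Each orbit $\gamma$ in $A$ has winding numbers $v_i\geq0$ around the $D_i$, and a {\it weight} $w(\gamma):=\sum_i\kappa_iv_i$. The action can be made as close as we like to minus the weight. We will assume
\[|\cA(\gamma)+w(\gamma)|<\tfrac1{10},\qquad H_\ell>-\tfrac1{10}.\]
The orbits of weight $\leq w$ span a subcomplex $F_wCF^*(H_\ell)$. This gives an exhaustive multiplicative filtration $F_wSH^*(A)$ with $F_{-1}=0$.
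\end{enumerate}

\subsection{The spectral sequence}

Fix $\ell$, and put cylindrical coordinates $z=e^{-2\pi(s+\sqrt{-1}\,t)}$ on $\C\setminus\{0\}$. A {\it thimble datum} consists of the following:
\begin{enumerate}
\item a family $(J_z)_{z\in\C}$ of $\omega$-tame almost complex structures which preserve each $TD_j$ and equal $J_\ell$ for large $|z|$;
\item a non-increasing function $\rho(s)$ which is $0$ for $|z|\leq3$ and $1$ for large $|z|$;
\item a small $z$-dependent vector field $\nu$ on $M$ which vanishes along $D$ and is zero unless $2<|z|<3$.
\end{enumerate}

For an orbit $\gamma$ in $A$, let $\cM_i(\gamma)$ be the space of maps $u:\C\to M$ solving
\begin{equation}\label{eq:thimble}
\partial_su+J_z(\partial_tu-\rho(s)X_{H_\ell})=\nu,\qquad\lim_{s\to-\infty}u(s,\cdot)=\gamma,
\end{equation}
with $u(0)\in D_i$ and $u\cdot D_j=\delta_{ij}$ for all $j$. The equation is tangent to each $D_j$, so positivity of intersections applies. Hence such a map meets $D$ only at $0$, and does so transversally. We write $\cM_i^0(\gamma)$ for the part of index $0$. The condition at $0$ is complex linear, so its regular points have signs in the usual way.

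Let $S_I$ be the torus bundle over $D_I\setminus\bigcup_{j\notin I}D_j$ formed by the unit circle bundles of $L_i$, $i\in I$. Put $S_\emptyset:=A$, and let $I(v)$ be the support of $v\in\N^k$. The {\it log cohomology} is
\[H^*_{\log}:=\bigoplus_{v\in\N^k}H^*(S_{I(v)};\K)\,t^v.\]
The product adds exponents, and multiplies cohomology classes after restricting them to $S_{I(v+v')}$. The monomial $t^v$ is even and has weight $\sum_i\kappa_iv_i$. We write $t_i$ for the monomial of the $i$th basis vector.

\begin{theorem}[{\cite[Theorem 1.1 and Section 3]{GP20}}]\label{thm:GP}
Over any commutative ring, the weight filtration gives a multiplicative spectral sequence converging to $SH^*(A)$, and there is a weight preserving ring isomorphism $H^*_{\log}\cong E_1$. For large $\ell$, the image of $t_i$ is represented by
\begin{equation}\label{eq:low}
\sum_{w(\gamma)=\kappa_i}\#\cM^0_i(\gamma)\,\gamma\ \in\ F_{\kappa_i}CF^*(H_\ell)/F_{\kappa_i-1}CF^*(H_\ell),
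\end{equation}
computed with a suitable regular thimble datum having $\nu=0$.
\end{theorem}

The last sentence is the definition of their low energy log PSS map on the class $1\in H^0(S_{\{i\}})$. The main work of this paper is the proof of the next statement.

\begin{theorem}\label{thm:permanent}
If the adapted form $\omega$ tames $J_M$, then every $t_i$ is a permanent cycle.
\end{theorem}

\subsection{Growth rates}

\begin{lemma}\label{lem:compare}
Let $\K$ be a field. There is a $C>0$ such that
\[a(w/C)\leq\dim F_wSH^*(A)\leq a(Cw)\]
for all large $w$.
\end{lemma}
\proof[Proof of Lemma \ref{lem:compare}]
The domains $A_\ell$ have a common completion. For a Liouville domain $B$ with this completion, let $G_\mu(B)\subset SH^*(A)$ be the image of the Floer cohomology of a Hamiltonian of slope $\mu$ with respect to $B$. By \cite[Section 4.1]{McL12}, $\dim G_\mu(A_1)$ and $a(\mu)$ bound each other after linear rescalings of $\mu$.

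If the radial coordinates of $B$ and $B'$ have ratio between $1/C$ and $C$, then continuation maps give $G_\mu(B)\subset G_{C\mu}(B')$. For large $\ell$ we have $A_1\subset A_\ell\subset A$, and $R_1$ is bounded on $A$. So one constant $C$ compares $A_1$ with all of these domains.

By (F3), $F_wCF^*(H_\ell)$ is the truncation at action $-w-\frac12$. So when $\lambda_\ell>w+1$, the image of its cohomology lies between $G_w(A_\ell)$ and $G_{w+1}(A_\ell)$. The lemma follows by taking the union over $\ell$.
\qed

\section{Growth rate linear algebra}\label{sec:algebra}

\begin{lemma}\label{lem:algebra}
Suppose that $\K$ is Noetherian and that $t_1,\dots,t_k$ are permanent cycles. Let $\vartheta_i\in F_{\kappa_i}SH^{\mathrm{ev}}(A)$ be lifts of them.
\begin{enumerate}
\item The spectral sequence degenerates at a finite page.
\item $SH^*(A)$ is a finite module over the subalgebra generated by the $\vartheta_i$.
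\item Suppose that $\K$ is a field and $SH^*(A)\neq0$. Let $d$ be the Krull dimension of $SH^{\mathrm{ev}}(A)$. Then $d$ is at most the depth of $D$. For large $w$, the function $\dim F_wSH^*(A)$ is a quasi-polynomial of the form $cw^d+O(w^{d-1})$ with $c>0$.
\end{enumerate}
\end{lemma}
\proof[Proof of Lemma \ref{lem:algebra}]
Let $\Lambda:=\K[T_1,\dots,T_k]$, where $T_i$ has weight $\kappa_i$ and acts on $E_1$ by $t_i$. Each $H^*(S_I;\K)$ is a finite $\K$-module. The subspaces $H^*(S_I)\prod_{i\in I}t_i$ generate $E_1$ over $\Lambda$, so $E_1$ is a Noetherian $\Lambda$-module.

Write $E_r=Z_r/B_r$ with
\[B_1\subset B_2\subset\dots\subset Z_2\subset Z_1=E_1.\]
By the Leibniz rule and induction, each $d_r$ is $\Lambda$-linear and all of these subspaces are $\Lambda$-submodules. The chain $B_r$ therefore stabilizes. The image of $d_r$ is $B_{r+1}/B_r$, so $d_r=0$ for large $r$. This proves (1). It also shows that $E_\infty=\operatorname{gr}SH^*(A)$ is a finite $\Lambda$-module.

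The $\vartheta_i$ are even, so they commute, and we let $T_i$ act on $SH^*(A)$ by $\vartheta_i$. Lift homogeneous generators of $E_\infty$ to elements $g_j\in F_{w_j}SH^*(A)$. Induction on $w$ gives
\begin{equation}\label{eq:good}
F_wSH^*(A)=\sum_j\Lambda_{\leq w-w_j}\,g_j.
\end{equation}
This proves (2).

By \eqref{eq:good}, $F$ is a good filtration of a finite $\Lambda$-module. By Hilbert--Serre theory, $\dim F_w$ is eventually a quasi-polynomial. Its degree is the dimension of the $\Lambda$-module $E_\infty$, which equals that of the $\Lambda$-module $SH^*(A)$. Since $\dim F_w$ is non-decreasing, its leading coefficient is constant.

The annihilator of $SH^*(A)$ is the kernel of $\Lambda\to SH^{\mathrm{ev}}(A)$, and this ring map is finite. So the degree is $d$. Finally $\prod_{i\in I}T_i$ annihilates $E_1$ whenever $D_I$ is empty. The quotient of $\Lambda$ by these monomials has dimension equal to the depth of $D$, and this bounds $d$.
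\qed

\section{Compactifications of algebraic varieties}

\subsection{Keeping the complex structure tame}

The deformation of $\omega_0$ to an adapted form need not tame $J_M$. We will need both properties at once.

\begin{lemma}\label{lem:tame}
There is an adapted form $\omega$ which tames $J_M$.
\end{lemma}
\proof[Proof of Lemma \ref{lem:tame}]
Take a regularization for any adapted form and shrink it slightly. We only use its tubular neighbourhoods, metrics and connections. Write $|v|^2=\omega_0(v,J_Mv)$. For a vector $v$ tangent to $U_i$, let $v_i$ be its vertical component for the connection on $L_i$. Let $\sigma_i:=r_i\,dr_i\wedge\alpha_i$ be the vertical area form. The constants $c,C>0$ below do not depend on the parameters $K,\delta,\epsilon$ which we are going to choose.

The structure $J_M$ preserves $TD_i$ and induces the positive orientation on $L_i$. Hence on $U_i$ we have
\begin{equation}\label{eq:normal}
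|(J_Mv)_i|\leq C|v_i|+Cr_i|v|,\qquad\sigma_i(v,J_Mv)\geq c|v_i|^2-Cr_i^2|v|^2.
\end{equation}

We first collapse small normal discs. Fix a smooth $\chi:[0,\infty)\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Let $g_i:M\to M$ multiply the fibres of $U_i$ by $\chi(r_i/\epsilon)$ and be the identity elsewhere. These maps commute, and $g:=g_1\circ\dots\circ g_k$ is homotopic to the identity.

At a given point let $I$ be the set of $i$ with $r_i\leq2\epsilon$. In a local trivialization of $U_I$, the map $g$ changes only the fibre coordinates. It moves them by $O(\epsilon)$, and its derivative is bounded independently of $\epsilon$. So
\[dg(v)=v+O\Big(\sum_{i\in I}|v_i|+\epsilon|v|\Big).\]
Together with \eqref{eq:normal}, this gives for small $\epsilon$
\begin{equation}\label{eq:collapse}
g^*\omega_0(v,J_Mv)\geq\tfrac12|v|^2-C\sum_{i\in I}|v_i|^2.
\end{equation}

We now add area in the normal directions. If $\epsilon\ll\delta$, there is a smooth $\beta:[0,\infty)\to[0,1]$ which is $1$ on $[0,2\epsilon]$, is $0$ on $[\delta,\infty)$ and satisfies $|r\beta'(r)|\leq\delta$. Put
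\[\eta_i:=\tfrac K2\,d\big(\beta(r_i)r_i^2\alpha_i\big)=K\big(\beta+\tfrac12r_i\beta'\big)\sigma_i+\tfrac K2\beta r_i^2\,d\alpha_i.\]
The form $d\alpha_i$ is pulled back from $D_i$, so it is bounded. By \eqref{eq:normal},
\[\eta_i(v,J_Mv)\geq cK\beta(r_i)|v_i|^2-CK\delta|v|^2.\]
Choose $K$ large, then $\delta$ small, and then $\epsilon$ small. By \eqref{eq:collapse} the closed form
\[\omega:=g^*\omega_0+\sum_i\eta_i\]
tames $J_M$, and it is cohomologous to $\omega_0$. Every form on the segment from $\omega_0$ to $\omega$ also tames $J_M$, so it is symplectic on each $D_I$.

On the set where $r_i<\epsilon$ for all $i\in I$, we have $g=g\circ\pi_I$. So $g^*\omega_0$ is pulled back from $D_I$ there, and so is $\eta_j$ for $j\notin I$. For $i\in I$ we have $\eta_i=\frac12d(Kr_i^2\alpha_i)$, which restricts to zero on $D_I$. Hence \eqref{eq:reg} holds after we shrink the neighbourhoods and multiply the metrics by $K$.
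\qed

\medskip
We fix this $\omega$ from now on. The $\omega$-tame almost complex structures which preserve every $TD_j$ form a contractible space. To see this, note that a regularization provides such a structure $J_0$ which is $\omega$-compatible. The Cayley transform $J\mapsto(J+J_0)^{-1}(J-J_0)$ identifies our space with the convex set of $J_0$-antilinear endomorphisms of norm $<1$ preserving every $TD_j$. So there are thimble data with $J_z=J_M$ for $|z|\leq3$, and any two thimble data are joined by a path.

\subsection{Discs with a pole}\label{sec:discs}

Fix $i$ and write $\kappa:=\kappa_i$. Let $\Delta$ be the closed unit disc and fix $p>2$. Let $\cH$ be the separable Banach algebra of $W^{1,p}$ functions on $\Delta$ which are holomorphic in the interior. Define
\[\cZ:=\{\phi\in\cH^N\ :\ z^{-\kappa}\phi(z)\in A\text{ for all }z\neq0\}.\]

For $\phi\in\cZ$, the map $z^{-\kappa}\phi$ extends to a holomorphic map $f_\phi:\Delta\to M$. Its pole at $0$ has order $\sum_j\kappa_j(f_\phi\cdot D_j)$, and this equals $\kappa$ exactly when $\phi(0)\neq0$. On the open set where $\phi(0)\neq0$, the map $f_\phi=[z^\kappa:\phi]$ depends continuously on $\phi$. Therefore
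\[\cZ_i:=\{\phi\in\cZ\ :\ f_\phi\cdot D_j=\delta_{ij}\text{ for all }j\}\]
is open and closed in that set.

A linear map $x:\C^N\to\C^n$ is a {\it frame} for $\phi$ if $x|_A$ is a local biholomorphism at every point of $f_\phi(\partial\Delta)$. This is an open condition on $\phi$.

For $\phi\in\cZ_i$, consider the holomorphic $W^{1,p}$ sections $\xi$ of $f_\phi^*TM$ with $\xi(0)\in TD_i$. These are the sections of $f_\phi^*TM(-\log D)$. Logarithmic vector fields do not increase pole order, so the products $z^\kappa\xi$ form a subspace $\cE_\phi\subset\cH^N$. For a frame $x$ we define
\[c(\phi,x):=\dim_\C\ \cH^n/x(\cE_\phi).\]
This is the number of zeros of the determinant of the bundle map
\[z^\kappa dx:f_\phi^*TM(-\log D)\to\Delta\times\C^n,\]
which is invertible along $\partial\Delta$. So $c(\phi,x)$ is finite and locally constant in $\phi\in\cZ_i$.

\begin{defn}
A {\it stratum} is a locally closed complex submanifold $\cT\subset\cH^N$ contained in $\cZ$, together with a map $x$ which is a frame for all of its points. We require $x$ to send each tangent space $T_\phi\cT$ isomorphically onto a closed subspace of $\cH^n$ of a fixed finite complex codimension $c(\cT)$.
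\end{defn}

The next proposition says that discs which have lost part of their pole form a smaller family than the discs which converge to them.

\begin{prop}\label{prop:frontier}
There is a countable collection of strata with the following property. Suppose that $\phi_m\in\cZ_i$ converges to $\phi$, that $\phi$ extends holomorphically across $\partial\Delta$, and that $\phi(0)=0$. Then $\phi$ lies in a stratum $(\cT,x)$ of the collection such that
\[c(\cT)\geq c(\phi_m,x)+1\]
for infinitely many $m$.
\end{prop}

For the proof we need a local description of $\cZ$. The following lemma is a Banach space version of Drinfeld's proof \cite{Dri02} of the Grinberg--Kazhdan theorem \cite{GK00}.

\begin{lemma}\label{lem:chart}
Suppose that $\phi_0\in\cZ$ extends holomorphically across $\partial\Delta$. Then there are an integer $e$, a finite dimensional complex analytic set $Y$, a closed analytic subset $Y_0\subset Y$, a ball $\cV\subset\cH^n$ and a homeomorphism $\Phi$ from $Y\times\cV$ to an open neighbourhood of $\phi_0$ in $\cZ$. There is also a map $x$ which is a frame throughout this neighbourhood. These satisfy the following:
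\begin{enumerate}
\item $\Phi(\mathbf y,\xi)$ vanishes at $z=0$ if and only if $\mathbf y\in Y_0$.
\item If $W\subset Y$ is a connected locally closed complex submanifold, then $(\Phi(W\times\cV),x)$ is a stratum of codimension $3ne-\dim W$.
\end{enumerate}
\end{lemma}
\proof[Proof of Lemma \ref{lem:chart}]
The proof has three steps.

{\it Step 1: reduction to $N-n$ equations.}
Fix generators of the ideal of $A$. Consider choices of linear coordinates $(x,y)\in\C^n\times\C^{N-n}$ and of $N-n$ linear combinations $G$ of these generators. Since $A$ is smooth, the choices for which $\det\partial_yG$ vanishes at a given point of $A$ have real codimension $2$. The loop $f_{\phi_0}|_{\partial\Delta}$ is real analytic, so for a generic choice this determinant is non-zero along the whole loop. Then $\{G=0\}$ coincides with $A$ near the loop, and $x$ is a frame.

Multiply $G(z^{-\kappa}\phi)$ by a large power of $z$ to get a tuple $P(\phi)$ of polynomials in $z$ and $\phi$, all divisible by $z$. If $\phi\in\cH^N$ is close to $\phi_0$ and $P(\phi)=0$, then $z^{-\kappa}\phi$ sends $\partial\Delta$ into $A$. So it satisfies all the equations of $A$ on $\Delta\setminus\{0\}$. Hence $\cZ=\{P=0\}$ near $\phi_0$.

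Put $B(\phi):=\partial_yP(\phi)$. For $\phi$ near $\phi_0$, the function $\det B(\phi)\in\cH$ vanishes at $0$ and has no zeros on $\partial\Delta$. So it is a unit of $\cH$ times a monic polynomial $q_\phi$ whose roots lie in the open disc. The degree $e$ of $q_\phi$ is constant, $q_\phi(0)=0$, and $q_\phi$ depends holomorphically on $\phi$ by the residue theorem.

{\it Step 2: division with remainder.}
Consider triples $\mathbf y=(q,a,b)$ close to $(q_{\phi_0},0,0)$. Here $q$ is monic of degree $e$ with $q(0)=0$, the entry $a\in\C[z]^n$ has degree $<3e$, and $b\in\C[z]^{N-n}$ has degree $<2e$. For fixed $q$, every $\phi\in\cH^N$ can be written uniquely as
\begin{equation}\label{eq:divide}
\phi=\bar\phi+(q^3\xi,\ q^2\eta),\qquad\bar\phi:=\phi_0+(a,b),
\end{equation}
with $\xi\in\cH^n$ and $\eta\in\cH^{N-n}$. This decomposition depends holomorphically on $(q,\phi)$. Since $\phi\equiv\bar\phi$ modulo $q^2$, for $\phi$ near $\phi_0$ we have $q=q_\phi$ if and only if $q$ divides $\det B(\bar\phi)$.

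Write $\bar B:=B(\bar\phi)$. Taylor expansion gives
\[P(\phi)=P(\bar\phi)+q^2\bar B\eta+q^3\partial_xP(\bar\phi)\xi+q^4\mathcal R,\]
where $\mathcal R$ is a polynomial in $z,q,\bar\phi,\xi,\eta$ which vanishes to second order in $(\xi,\eta)$. Multiplication by the adjugate matrix $\adj\bar B$ is injective. So $P(\phi)=0$ is equivalent to
\begin{equation}\label{eq:adj}
(\adj\bar B)P(\bar\phi)+q^2(\det\bar B)\eta+q^3(\adj\bar B)\big(\partial_xP(\bar\phi)\xi+q\mathcal R\big)=0.
\end{equation}
If $q$ divides $\det\bar B$, this forces $q^3$ to divide $(\adj\bar B)P(\bar\phi)$.

Let $Y$ be the set of triples near $(q_{\phi_0},0,0)$ satisfying these two divisibility conditions. It is cut out by finitely many holomorphic equations, namely the vanishing of the two remainders.

Let $U$ be the quotient of $\det\bar B$ by $q$, and let $V$ be the quotient of $(\adj\bar B)P(\bar\phi)$ by $q^3$. These are holomorphic functions of the triple, whether or not the remainders vanish. For $\mathbf y\in Y$, equation \eqref{eq:adj} becomes
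\[V+U\eta+(\adj\bar B)\big(\partial_xP(\bar\phi)\xi+q\mathcal R\big)=0.\]
At the base point, $V=0$ and $U$ is a unit of $\cH$. By the implicit function theorem, this equation has a unique small solution $\eta$, depending holomorphically on the triple and on $\xi$. Substituting it into \eqref{eq:divide} defines a holomorphic map $\Phi(\mathbf y,\xi)$.

In the other direction, let $\Psi(\phi):=(q_\phi,a,b,\xi)$ be given by \eqref{eq:divide} with $q=q_\phi$. This is holomorphic on a neighbourhood of $\phi_0$ in $\cH^N$. We have shown that, after shrinking $Y$ and choosing a small ball $\cV$, the maps $\Phi$ and $\Psi$ are inverse homeomorphisms between $Y\times\cV$ and an open neighbourhood of $\phi_0$ in $\cZ$.

{\it Step 3: the two properties.}
Since $q(0)=0$, we have $\phi(0)=\bar\phi(0)$. So (1) holds with $Y_0:=\{\bar\phi(0)=0\}$.

The restriction of $\Phi$ to $W\times\cV$ is an embedding because $\Psi$ is a holomorphic left inverse. We have
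\[x\circ\Phi=x(\phi_0)+a+q^3\xi.\]
Multiplication by $q^3$ on $\cH^n$ has index $-3ne$. So the derivative of $x\circ\Phi$ on $W\times\cV$ is Fredholm of complex index $\dim W-3ne$. It is also injective. Indeed, a tangent vector to the image is determined by its boundary values. These lie in $z^\kappa TA$, and $x$ is injective there. This proves (2).
\qed

\proof[Proof of Proposition \ref{prop:frontier}]
By separability, countably many charts from Lemma \ref{lem:chart} cover all the elements of $\cZ$ which extend across $\partial\Delta$. In each chart, consider each irreducible component $Y'$ of $Y$ which is not contained in $Y_0$. Write $Y'\cap Y_0$ as a countable union of connected complex manifolds $W$. Since $Y'$ is irreducible, $\dim W<\dim Y'$. Our collection consists of all the resulting strata $\Phi(W\times\cV)$.

Now choose one of these charts containing $\phi$. Write $\phi=\Phi(\mathbf y,\xi)$, and $\phi_m=\Phi(\mathbf y_m,\xi_m)$ for large $m$. Irreducible components are locally finite, so infinitely many $\mathbf y_m$ lie in one component $Y'$. It is not contained in $Y_0$ because $\phi_m(0)\neq0$. We have $\mathbf y\in Y'\cap Y_0$, so $\mathbf y$ lies in one of the manifolds $W$. Put $\cT:=\Phi(W\times\cV)$.

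Fix such an $m$. The regular locus $Y'_{\mathrm{reg}}$ is dense in $Y'$, and $\cZ_i$ is open in $\cZ$. So the stratum $\cT':=\Phi(Y'_{\mathrm{reg}}\times\cV)$ contains a point $\phi'\in\cZ_i$ so close to $\phi_m$ that $c(\phi',x)=c(\phi_m,x)$.

Near $\phi'$, the stratum $\cT'$ consists of holomorphic discs in $M$ sending $0$ to $D_i$. Differentiating shows that $T_{\phi'}\cT'\subset\cE_{\phi'}$. Therefore
\[c(\phi_m,x)=c(\phi',x)\leq c(\cT')=3ne-\dim Y'<3ne-\dim W=c(\cT).\]
\qed

\section{The growth rate of affine varieties}\label{sec:affine}

We keep $i$ and $\kappa=\kappa_i$ fixed. Choose $\ell$ so large that $\lambda_\ell>\kappa+1$ and that \eqref{eq:low} represents $t_i$, and drop $\ell$ from the notation. Theorem \ref{thm:permanent} will follow from the next proposition.

\begin{prop}\label{prop:cocycle}
Take a thimble datum with $J_z=J_M$ for $|z|\leq3$ and with $\nu$ generic. Then each $\cM_i^0(\gamma)$ is a finite set of regular solutions, and
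\[\Theta_i:=\sum_\gamma\#\cM_i^0(\gamma)\,\gamma\]
is a cocycle in $F_\kappa CF^*(H)$.
\end{prop}

Three lemmas are needed first. The first two hold for any thimble datum, and uniformly for a compact family of data. They are variants of estimates in \cite{GP21,GP20}. For $u\in\cM_i(\gamma)$ put
\[\cA_u(s):=-\int u(s,\cdot)^*\theta+\rho(s)\int_0^1H(t,u(s,t))\,dt\]
and
\[E(u):=\int\omega(\partial_su,J_z\partial_su)\,ds\,dt.\]

\begin{lemma}\label{lem:energy}
If $\nu$ is small enough, then $\cA_u(s)\geq-\kappa-\frac15$ for all $s$, and
\[\tfrac12E(u)\leq\kappa-w(\gamma)+\tfrac3{10}.\]
In particular $w(\gamma)\leq\kappa$, and $E(u)<1$ if $w(\gamma)=\kappa$.
\end{lemma}
\proof[Proof of Lemma \ref{lem:energy}]
By \eqref{eq:stokes}, $\cA_u(s)\to-\kappa$ as $s\to+\infty$. By \eqref{eq:thimble},
\[-\cA_u'(s)=\int_0^1\omega\big(\partial_su,J_z(\partial_su-\nu)\big)\,dt-\rho'(s)\int_0^1H\,dt.\]
By tameness, the first integrand is at least $\frac12\omega(\partial_su,J_z\partial_su)-C|\nu|^2$. We take $\nu$ so small that the error term integrates to less than $\frac1{10}$. The last term is at least $-\frac1{10}|\rho'(s)|$. Now integrate from $s$ to $+\infty$, let $s\to-\infty$, and use (F3).
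\qed

\begin{lemma}\label{lem:compact}
Every sequence $u_m\in\cM_i(\gamma)$ has a subsequence which converges to a solution $u:\C\to M$ of the equation in \eqref{eq:thimble}, followed by a possibly empty chain of Floer cylinders. The only possible bubbles are attached to $u$ at $z=0$. The cylinders, the breaking orbits and $u(\C\setminus\{0\})$ all lie in $A$.
\end{lemma}
\proof[Proof of Lemma \ref{lem:compact}]
The energy is bounded, so Gromov--Floer compactness in the closed manifold $M$ gives a broken limit with bubbles.

Suppose that a breaking orbit lies in $D$. Then there are $s_m\to-\infty$ such that the loops $u_m(s_m,\cdot)$ lie on the outer side of the shell. Lemma \ref{lem:max} gives $\cA_{u_m}(s_m)\leq-\lambda<-\kappa-1$, which contradicts Lemma \ref{lem:energy}. So all breaking orbits lie in $A$. It follows that neither $u$ nor any of the cylinders is contained in $D$. Hence they meet $D$ in isolated points, with positive multiplicities.

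Let $v$ be one of these components, where we include trivial cylinders carrying bubbles. Take a point of its domain other than $z=0$. Choose a small disc $B$ around it which contains no other bubble point and no other point of $v^{-1}(D)$. The corresponding discs $B_m$ in the domain of $u_m$ are mapped into $A$. By \eqref{eq:stokes},
\[\lim_m\int_{B_m}u_m^*\omega=\int_{\partial B}v^*\theta=\int_Bv^*\omega-\sum_j\kappa_j\,(v|_B\cdot D_j).\]
The left hand side is $\int_Bv^*\omega$ plus the area of the bubbles at our point. So this area and the local intersection numbers, which are all non-negative, must vanish.
\qed

\medskip
From now on assume that $J_z=J_M$ for $|z|\leq3$. Let $u$ be a solution of \eqref{eq:thimble}, asymptotic to an orbit in $A$, with $u(\C\setminus\{0\})\subset A$. Then $u$ is a meromorphic map to $\C^N$ on $|z|<2$. If its pole has order at most $\kappa$, we put
\[\phi_u:=z^\kappa u|_\Delta\in\cZ.\]

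Let $x$ be a frame for $\phi_u$, and let $\Sigma:=\{|z|\geq1\}$. Glue $u^*TA|_\Sigma$ to $\Delta\times\C^n$ along $\partial\Delta$ by the isomorphism $z^\kappa dx$. The linearized equation on $\Sigma$ and $\bar\partial$ on $\Delta$ define a Cauchy--Riemann operator on the glued bundle. We write $\iota(u,x)$ for its real index. This number depends only on $x$ and $u|_\Sigma$. It is locally constant in $u|_\Sigma$, and it is additive under gluing Floer cylinders to the end.

\begin{lemma}\label{lem:index}
For $u\in\cM_i(\gamma)$ we have
\[\ind(u)=\iota(u,x)-2c(\phi_u,x).\]
For generic $\nu$, all the spaces $\cM_i(\gamma)$ are regular and the following holds. If $u$ is a solution as above and $\phi_u$ lies in a stratum $(\cT,x)$ from Proposition \ref{prop:frontier}, then
\[\iota(u,x)-2c(\cT)\geq0.\]
\end{lemma}
\proof[Proof of Lemma \ref{lem:index}]
Let $\cF\subset\cH^n$ be a closed complex subspace of finite codimension $c$. Consider the $W^{1,p}$ sections $\xi$ of $u^*TA|_\Sigma$ for which $z^\kappa dx(\xi)|_{\partial\Delta}$ is the boundary value of an element of $\cF$. Let $D_\cF$ be the linearized operator on this space, with values in $L^p$ sections over $\Sigma$.

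When $\cF=\cH^n$, the domain is the space of sections of the glued bundle which are holomorphic over $\Delta$. Since $\bar\partial$ is surjective over $\Delta$, the operator $D_{\cH^n}$ has the same kernel and cokernel as the glued operator. So in general $D_\cF$ is Fredholm of index $\iota(u,x)-2c$.

The same argument applies to sections of $u^*TM$ whose value at $0$ is tangent to $D_i$. It shows that the linearized operator of $\cM_i(\gamma)$ has the same kernel and cokernel as $D_\cF$ for $\cF=x(\cE_{\phi_u})$. This proves the index formula.

Now fix a stratum $(\cT,x)$ and an orbit in $A$. Consider pairs $(\phi,v)$, where $\phi\in\cT$, the map $v:\Sigma\to A$ is of class $W^{1,p}$ and asymptotic to the orbit, and $v=z^{-\kappa}\phi$ on $\partial\Delta$. Restriction of $v$ to the boundary is a submersion onto the $W^{1-1/p,p}$ loops in $A$. So these pairs form a separable Banach manifold. Equation \eqref{eq:thimble} on $\Sigma$ is a Fredholm section over it. Its zeros are the solutions $u$ with $\phi_u\in\cT$, and its linearization is $D_\cF$ with $\cF=x(T_\phi\cT)$.

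Let $\nu$ vary in a separable Banach space of smooth perturbations, as usual. The universal linearization is surjective. Indeed, an element annihilating its image solves the adjoint equation in the interior of $\Sigma$. It vanishes on $2<|z|<3$, because $v$ maps this annulus into $A$, where $\nu$ is unconstrained. So it is zero by unique continuation. The same reasoning applies to $\cM_i(\gamma)$.

There are only countably many strata and orbits. By the Sard--Smale theorem, all of these problems are regular for generic $\nu$. In particular they have no solutions of negative index.
\qed

\proof[Proof of Proposition \ref{prop:cocycle}]
Let $u_m\in\cM_i(\gamma)$ be a sequence of solutions of index $0$ or $1$. Pass to a subsequence with limit $(u,v_1,\dots,v_r)$ as in Lemma \ref{lem:compact}. We claim that there is no bubbling at $z=0$.

The maps $z^\kappa u_m$ are holomorphic on $|z|<2$, and they converge uniformly on the circle $|z|=\frac32$. By Cauchy's formula they converge with all derivatives on $\Delta$. So $u$ has a pole of order at most $\kappa$, the elements $\phi_{u_m}\in\cZ_i$ converge to $\phi_u$ in $\cH^N$, and $\phi_u$ extends across $\partial\Delta$.

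Suppose that $\phi_u(0)=0$. Proposition \ref{prop:frontier} gives a stratum $(\cT,x)$ containing $\phi_u$, with $c(\cT)\geq c(\phi_{u_m},x)+1$ for infinitely many $m$. There is no bubbling over $\Sigma$, so for large $m$
\[\iota(u_m,x)=\iota(u,x)+\sum_j\ind(v_j)\geq\iota(u,x).\]
Here the inequality holds because the cylinders $v_j$ lie in $A$ and are regular. By Lemma \ref{lem:index},
\[0\leq\iota(u,x)-2c(\cT)\leq\iota(u_m,x)-2c(\phi_{u_m},x)-2=\ind(u_m)-2<0.\]
This is a contradiction.

So $\phi_u(0)\neq0$. Then $u_m=[z^\kappa:\phi_{u_m}]$ converges smoothly to $u$ on $\Delta$, which proves the claim. Also $u\in\cM_i(\gamma')$ for some orbit $\gamma'$ in $A$.

The rest is standard Floer theory. We have $\ind(u)\geq0$, and each non-trivial cylinder has index at least $1$. So $\cM_i^0(\gamma)$ is finite. By gluing, the index $1$ part of $\cM_i(\gamma)$ is the interior of a compact oriented $1$-manifold. Its boundary consists of pairs formed by an element of some $\cM_i^0(\gamma')$ and a rigid Floer cylinder in $A$ from $\gamma'$ to $\gamma$. Counting the boundary gives $\partial\Theta_i=0$. Finally $\Theta_i\in F_\kappa CF^*(H)$ by Lemma \ref{lem:energy}.
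\qed

\proof[Proof of Theorem \ref{thm:permanent}]
Join the datum of Proposition \ref{prop:cocycle} to the datum of Theorem \ref{thm:GP} by a generic path of thimble data with $\nu$ small. Consider the parameterized moduli spaces for orbits $\gamma$ of weight exactly $\kappa$.

By Lemma \ref{lem:energy} their elements have energy less than $1$. The class $[\omega]$ is integral, so no sphere can bubble off, even at $z=0$. By Lemma \ref{lem:compact} they break only along orbits in $A$. Such an orbit has weight $\leq\kappa$ by Lemma \ref{lem:energy}, and weight $\geq\kappa$ because the differential respects the filtration.

The usual cobordism argument now shows that $\Theta_i$ is cohomologous to \eqref{eq:low} in $F_\kappa CF^*(H)/F_{\kappa-1}CF^*(H)$. So $t_i$ is the leading term of the cocycle $\Theta_i$, and all differentials vanish on it.
\qed

\proof[Proof of Theorems \ref{thm:fg} and \ref{thm:growth}]
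Use the form $\omega$ from Lemma \ref{lem:tame}. By Theorem \ref{thm:permanent}, Lemma \ref{lem:algebra} applies with $\vartheta_i:=[\Theta_i]$. Part (2) of that lemma is Theorem \ref{thm:fg}. For Theorem \ref{thm:growth}, choose a polarized compactification of depth $m_A$, and combine part (3) with Lemma \ref{lem:compare}.
\qed

\section{Cotangent bundles}

Write $\mathbb H_*(Q;\K):=H_{*+\dim Q}(\cL Q;\K)$ for loop homology with the Chas--Sullivan product.

\proof[Proof of Corollary \ref{cor:cotangent}]
Symplectomorphic completions of Liouville domains have isomorphic symplectic cohomology rings \cite{Sei08}. If $Q$ is spin or $\K=\Z/2$, then $SH^*(T^*Q;\K)$ is isomorphic as a ring to $\mathbb H_*(Q;\K)$ \cite{AbSc10,Abo15}. So Theorem \ref{thm:fg} gives finite generation. Over $\Z$ the torsion elements form an ideal in a Noetherian ring. This ideal is finitely generated, so one positive integer kills it.
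\qed

\proof[Proof of Corollary \ref{cor:example}]
The manifold $Q$ is an $S^5$-bundle over $S^3\times S^3$. It is $2$-connected, and hence spin. Consider the Serre spectral sequences of
\[\Omega S^5\to\Omega Q\to\Omega S^3\times\Omega S^3\qquad\text{and}\qquad\Omega Q\to\cL Q\to Q.\]
They show that, over any field, the first $j$ Betti numbers of $\Omega Q$ or $\cL Q$ have sum $O(j^3)$. By approximation with broken geodesics, loops of length $\leq\lambda$ contribute homology only in degrees $O(\lambda)$. So both growth rates are at most $3$.

By Corollary \ref{cor:cotangent}, it remains to show that $\mathbb H:=\mathbb H_*(Q;\Q)$ is not finitely generated. The Euler class of the bundle is non-zero, so the minimal model of $Q$ is
\[\Lambda(x_3,y_3,z_5),\qquad dz=xy.\]
Hence $H_*(\Omega Q;\Q)$ is the enveloping algebra of the Heisenberg Lie algebra with basis in degrees $2,2,4$. Its centre is a polynomial ring $\Q[\zeta]$ on one generator.

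By \cite{FTV07}, $\mathbb H$ is isomorphic as a graded algebra to the Hochschild cohomology of $C^*(Q;\Q)$. By \cite{FTV04}, there is then a map of graded algebras $\mathbb H\to H_*(\Omega Q;\Q)$ whose kernel $\mathfrak n$ is a nilpotent ideal and whose image is central.

Suppose that $\mathbb H$ is finitely generated, and so Noetherian. Then each of the finitely many non-zero quotients $\mathfrak n^j/\mathfrak n^{j+1}$, $j\geq0$, is a finite graded module over $\mathbb H/\mathfrak n\subset\Q[\zeta]$. So the Betti numbers of $\cL Q$ are bounded.

On the other hand, by \cite{VS76} the space $\cL Q$ has the model
\[\Lambda(x,y,z,\bar x_2,\bar y_2,\bar z_4),\qquad dz=xy,\quad d\bar z=x\bar y-\bar xy,\]
with the other generators closed. Every coboundary lies in the ideal $(x,y)$. So the cocycles $\bar x^a\bar y^b$ are linearly independent in cohomology, and $b_{2j}(\cL Q)\geq j+1$. This is a contradiction.
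\qed

\section{Appendix: A maximum principle}

We use the data of (F2) and omit $\ell$. The following is a variant of \cite[Lemma 7.2]{AbSe10} with one free boundary circle.

\begin{lemma}\label{lem:max}
Let $u:(-\infty,s_0]\times S^1\to A$ solve the Floer equation and converge to an orbit in $A$. If the loop $u(s_0,\cdot)$ lies on the outer side of the shell, then $\cA(u(s_0,\cdot))\leq-\lambda$.
\end{lemma}
\proof[Proof of Lemma \ref{lem:max}]
Choose a regular value $c\in(R^-,R^+)$ of $R\circ u$. Let $\Omega$ be the set of points which are mapped to $\{R=c\}$ or to its outer side. This is a compact surface. Its boundary is the circle $\{s=s_0\}$ together with a part $\partial_c\Omega$ mapped to $\{R=c\}$. By Stokes' theorem $\int_{\partial_c\Omega}dt=-1$, and
\[0\leq\int_\Omega\omega(\partial_su,J\partial_su)\,ds\,dt=-\cA(u(s_0,\cdot))+\int_{\partial_c\Omega}(u^*\theta-H\,dt).\]

Put $\zeta:=du-X_H\otimes dt$, so that $\zeta=-J\circ\zeta\circ j$. On the shell we have $\theta(X_H)=H+\lambda$, $\theta\circ J=dR$ and $dR(X_H)=0$. So along $\partial_c\Omega$,
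\[u^*\theta-H\,dt=\theta\circ\zeta+\lambda\,dt=-d(R\circ u)\circ j+\lambda\,dt.\]
If $v$ is a positive tangent vector to $\partial_c\Omega$, then $jv$ points into $\Omega$, and so $d(R\circ u)(jv)\geq0$. Hence the boundary integral is at most $-\lambda$, which gives the lemma.
\qed

\end{document}
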